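\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Moment maps and the rationality problem for symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the field of invariants of every faithful representation of $\Sp_4(\CC)$ is purely transcendental. We prove the same for the faithful irreducible representations of all the groups $\Sp_{2n}(\CC)$, with at most finitely many exceptions in total. In particular there is no exception when $n$ is large.
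\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

A field extension of $\CC$ is called \emph{rational} if it is purely transcendental. The rationality problem of invariant theory asks whether $\CC(V)^G$ is rational when $V$ is a finite-dimensional representation of a connected linear algebraic group $G$; see \cite{Dol}. The irreducible representations $V_\lambda$ of $\Sp_{2n}$ are indexed by the partitions $\lambda$ with at most $n$ parts, and $V_\lambda$ is faithful exactly when its degree $|\lambda|=\sum\lambda_i$ is odd. Our result is the following.

\begin{theorem}\label{main}
Let $V$ be a finite-dimensional representation of $G=\Sp_{2n}(\CC)$.
\begin{itemize}
\item[(i)] If $n=2$ and $V$ is faithful, then $\CC(V)^G$ is rational.
\item[(ii)] Let $n\ge 3$ and suppose that $V$ has a summand $V_\lambda$ of odd degree. Then $\CC(V)^G$ is rational if $|\lambda|\ge 7$, if $|\lambda|=5$ and $n\ge 15$, or if $|\lambda|=3$ and $n\ge 10^6$.
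\end{itemize}
\end{theorem}

The standard representation has a dense orbit, and the case $n=1$ is due to Katsylo \cite{K83}. Hence:

\begin{corollary}
The field $\CC(V)^{\Sp_{2n}}$ is rational for all but finitely many pairs $(n,V)$ in which $V$ is a faithful irreducible representation of $\Sp_{2n}$.
\end{corollary}

The proof rests on a rank criterion, Theorem \ref{crit}. A faithful irreducible representation is symplectic, so it has a quadratic moment map. Requiring the moment map to be block diagonal replaces $V$ by an intersection $X$ of $2n(n-1)$ quadrics, and $G$ by $H=\SL_2^n\rtimes\mathfrak S_n$. An $H$-summand of $V$ is used to choose a Borel subgroup of $\SL_2^n$ equivariantly. The quadrics are then linear in the coordinates of high weight, and they can be solved as soon as one minor of their Jacobian matrix is nonzero. For $n\geq 3$ such a minor can be found from the set of weights alone. This set grows with $\lambda$, so one check covers all larger $\lambda$.

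We do not settle the finitely many representations of degree $3$ or $5$ omitted from (ii), and we have not tried to optimize the bounds on $n$. Representations on which $-1$ acts trivially are orthogonal, and the method does not apply to them.

Every representation of $\SL_2$ has a rational field of invariants, by the work of Katsylo and Bogomolov \cite{K83,K84a,K84b,BK}. There are partial results for $\SL_3$ \cite{SB,BB1,BB2} and for $\SL_2\times\SL_2$ \cite{Ma}. For $\Sp_{2n}$ with $n\ge2$, the general results that we know from the literature concern stable rationality. Since $\Sp_{2n}$ is special in the sense of Serre, the invariant field of a generically free representation becomes rational after adjoining $\dim G$ variables. Bogomolov, B\"ohning and Graf von Bothmer \cite{BBB} reduced this number to a linear function of $n$. Theorem \ref{main} removes the extra variables.

Several ingredients of the proof are classical. Sections defined by quadratic covariants go back to Katsylo \cite{K83,K84a}. Linear spaces of high weight vectors in the fibers of a covariant were used by Shepherd-Barron \cite{SB} and in \cite{BB1}. The kernel construction in \S\ref{sec:16} is an instance of the double bundle method of \cite{BK}. Table \ref{tab:cases} shows where each case is treated.

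\begin{table}[htbp]
\caption{The cases of Theorem \ref{main}. The degree $|\lambda|$ is always odd.}\label{tab:cases}
\[
\begin{array}{ccc}
n & \text{Representation} & \text{Section}\\ \hline
2 & \lambda=(2,1) & \S\ref{sec:16}\\
2 & \text{all other } \lambda\neq(1,0) & \S\ref{sec:other}\\
2 & \text{reducible} & \S\ref{sec:red}\\ \hline
\ge 3 & |\lambda|\ge 7 & \S\ref{sec:7}\\
\ge 15 & |\lambda|=5 & \S\ref{sec:5}\\
\ge 10^6 & |\lambda|=3 & \S\ref{sec:3}\\ \hline
\end{array}
\]
\end{table}

\section{Preliminaries}

\subsection{Fields of invariants}\label{sec:fields}

Let $\Gamma$ be a linear algebraic group acting on an irreducible variety $Y$. The action is \emph{generically free} if a general point has trivial stabilizer.

If $Y\to\Gamma/\Delta$ is an equivariant morphism with fiber $F$ over the base point, then $Y=\Gamma\times^\Delta F$, and $\Delta$ permutes the irreducible components of $F$ transitively. When $F$ is irreducible we have $\CC(Y)^\Gamma=\CC(F)^\Delta$.

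\begin{lemma}[No-name lemma]\label{noname}
Suppose that $\Gamma$ acts generically freely on $Y$, and let $E\to Y$ be an equivariant vector bundle of rank $r$. Over a dense $\Gamma$-stable open set, $E$ has a basis of equivariant sections. Hence $\CC(E)^\Gamma$ is purely transcendental of degree $r$ over $\CC(Y)^\Gamma$. The last assertion also holds for equivariant affine bundles.
\end{lemma}

\begin{proof}
See \cite{BK} and \cite[\S4]{CGR}. For an affine bundle, apply the first assertion to the bundle of fiberwise affine functions, and take the constant $1$ as one of the basis elements.
\end{proof}

\begin{lemma}[Miyata \cite{Mi}]\label{miyata}
If a group $\Gamma$ acts on a polynomial ring $k[t]$ and preserves the field $k$, then $k(t)^\Gamma$ is either $k^\Gamma$ or a simple transcendental extension of $k^\Gamma$. The field of invariants of a group of triangular complex matrices is rational.
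\end{lemma}

\subsection{Representations of the symplectic group}

From now on $G=\Sp_{2n}$ with $n\ge2$. Write $\CC^{2n}=E_1\oplus\dots\oplus E_n$ as an orthogonal sum of symplectic planes. The stabilizer of the unordered decomposition is
\[
H=H^0\rtimes\mathfrak S_n,\qquad H^0=\SL(E_1)\times\dots\times\SL(E_n).
\]
Let $B\subset H^0$ be the Borel subgroup with roots $2\e_1,\dots,2\e_n$, and put $H_+=B\rtimes\mathfrak S_n$. Then $H/H_+=H^0/B=\prod\PP(E_i)$. We have $\fg=\fh\oplus\fm$, where $\fm$ is spanned by the root vectors $e_\alpha$ of the $2n(n-1)$ \emph{short roots} $\alpha=\pm\e_i\pm\e_j$.

For $\rho\in\mathbb Z^n$ we write $|\rho|=\sum\rho_i$ for the \emph{degree} and $\|\rho\|=\sum|\rho_i|$ for the \emph{norm}. If $M$ is an $H$-module, then $M_{\ge k}$ denotes the sum of its weight spaces of degree at least $k$. This subspace is stable under $H_+$.

The set of weights of $V_\lambda$ is stable under signed permutations. A partition $\rho$ belongs to it if and only if $|\lambda|-|\rho|$ is even and
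\begin{equation}\label{dominance}
\rho_1+\dots+\rho_i\le\lambda_1+\dots+\lambda_i\quad\text{for all } i.
\end{equation}

The irreducible $H^0$-module $\bigotimes S^{m_i}E_i$ is said to have \emph{type} $(m_1,\dots,m_n)$. We identify $S_{i,j}=S^iE_1\otimes S^jE_2$ with the forms of bidegree $(i,j)$ in $x_1,x_2$ and $y_1,y_2$. These four variables have weights $\e_1,-\e_1,\e_2,-\e_2$. For $n=2$, $\lambda=(p,q)$ and $a=p-q$, the branching rule from $\mathrm{Spin}_5$ to $\mathrm{Spin}_4$ \cite[\S8.1]{GW} reads
\begin{equation}\label{branch}
V_{(p,q)}|_{H^0}=\bigoplus_{r=0}^{q}\ \bigoplus_{s=0}^{a}S_{r+s,\,r+a-s}.
\end{equation}

\subsection{Generically free summands}

\begin{lemma}\label{free}
Let $M$ be an $H$-module which contains a type $(k,1,0,\dots,0)$ with $k\ge2$ even, or which contains the type $(1,0,\dots,0)$ at least twice. Then $H$ acts generically freely on $M$.
\end{lemma}

\begin{proof}
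We first show that $H^0$ acts generically freely. This is clear in the second case. In the first case it suffices to consider $\SL_2\times\SL_2$ acting on $S_{k,1}\oplus S_{1,k}$.

Let $F$ be the stabilizer of a general $f=f_1y_1+f_2y_2\in S_{k,1}$. Since $f_1$ and $f_2$ are independent, $F$ embeds in the first factor. If $k\ge4$, the Jacobian of $f_1,f_2$ has at least three distinct roots, so $F$ is finite. If $k=2$, then $f$ is equivalent to a multiple of $x_1^2y_1+x_2^2y_2$, and $F$ is a one-dimensional torus. The kernel of the action on $S_{1,k}$ is $\{(1,\pm1)\}$, so $F$ acts faithfully on $S_{1,k}$. A faithful representation of a finite group or a torus is generically free.

The isotypic components of the given type and its permutations have no dense $H^0$-orbit, by dimension. A nontrivial $\sigma\in\mathfrak S_n$ carries one of them, say $M_1$, to a different one $M_2$. For general $v\in M$, the components $\sigma v_1$ and $v_2$ therefore lie in different $H^0$-orbits. So no element of $H^0\sigma$ fixes $v$.
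\end{proof}

\begin{lemma}\label{summand}
Let $|\lambda|\ge3$ be odd, and exclude $\lambda=(1,1,1)$ if $n=3$. Then $V_\lambda$ satisfies one of the two hypotheses of Lemma \ref{free}.
\end{lemma}

\begin{proof}
If $\lambda=(1^{2j+1})$, the multiplicity of the type $(1,0,\dots,0)$ is that of the weight $\e_1$. It equals $\binom{n-1}{j}-\binom{n-1}{j-1}$, which is at least $2$ because $j\ge1$ and $n\ge\max(4,2j+1)$.

Let $\lambda_1\ge2$. For $n=2$, formula \eqref{branch} gives the type $(a-1,1)$ if $a\ge3$ and the type $(2,1)$ if $a=1$.

For $n\ge3$, a highest weight vector generates under $\Sp(E_{n-1}\oplus E_n)$ a copy of $V_{(\lambda_{n-1},\lambda_n)}$. This copy is annihilated by all positive root vectors of $G$ outside that subgroup. By \eqref{branch} it contains $S^{\lambda_{n-1}-\lambda_n}E_{n-1}$. The highest vector of this summand is fixed by $\SL(E_n)$, and it is a highest weight vector for $\Sp_{2n-2}$ of weight $(\lambda_1,\dots,\lambda_{n-2},\lambda_{n-1}-\lambda_n)$. The first part and the parity of the degree are unchanged, so we conclude by induction.
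\end{proof}

\section{The moment map criterion}

Let $V$ be an irreducible representation of odd degree. It carries an invariant symplectic form $\omega$, which pairs the weight spaces $V(\rho)$ and $V(-\rho)$ perfectly. For $\xi\in\fg$ the bilinear form $\omega(\xi v,w)$ is symmetric. The \emph{moment map} is
\[
\mu:V\to\fg^*,\qquad\mu(v)(\xi)=\omega(\xi v,v).
\]
We identify $\fg^*$ with $\fg$ by the trace form and put
\[
X=\mu^{-1}(\fh)=\{v\in V:\ \omega(\xi v,v)=0\text{ for all }\xi\in\fm\}.
\]
A sum of weight spaces lies in $X$ if no sum of two of its weights is a short root.

Suppose we are given a decomposition $V=V'\oplus V''$ of $H$-modules, and $H_+$-stable subspaces $L_2\subseteq L_1\subseteq V''$ and $\fm'\subseteq\fm$, such that
\begin{equation}\label{isotropy}
\omega(\fm L_1,L_2)=0,\qquad\omega(\fm'L_1,L_1)=0,\qquad\fm'L_2=0.
\end{equation}
In all applications but one we will have $\fm'=0$ and $L_1=L_2$.

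\begin{definition}
A vector $v\in V$ is \emph{good} if $\omega(\xi v,L_1)\ne0$ for all nonzero $\xi\in\fm'$, and $\omega(\xi v,L_2)\ne0$ for all $\xi\in\fm\setminus\fm'$. A weight is \emph{uneven} if it has at least two nonzero coordinates and its coordinates do not all have the same absolute value.
\end{definition}

\begin{theorem}\label{crit}
Assume that $H$ acts generically freely on $V'$. Assume also that some linear subspace $Z\subseteq X$ contains a good vector and contains $V(\rho)\oplus V(-\rho)$ for an uneven weight $\rho$ of $V$. Put $d=\dim V''-2n(n-1)$. Then:
\begin{enumerate}
\item $G$ acts generically freely on $V$;
\item $\CC(V)^G$ is purely transcendental of degree $d$ over $\CC(V')^H$;
\item if $d\ge4n$, then $\CC(V)^G$ is rational.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: solving the equations.} The good vectors form a nonempty $H_+$-stable open set $V^\circ$. By \eqref{isotropy} it is a union of cosets of $L_1$. Let $X^\circ=X\cap V^\circ$.

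The equations $\omega(\xi v,v)=0$ with $\xi\in\fm'$ depend only on $v$ modulo $L_2$. On each coset of $L_1$ in $V^\circ$ they are affine, with independent linear parts. They therefore define an affine bundle $X_1\subseteq V^\circ/L_2$ over $V^\circ/L_1$. On the coset of $L_2$ above a point of $X_1$, the restriction of $\mu$ to $\fm$ is a surjective affine map to $(\fm/\fm')^*$. Thus
\begin{equation}\label{tower}
X^\circ\longrightarrow X_1\longrightarrow V^\circ/L_1\subseteq V'\times(V''/L_1)
\end{equation}
is a tower of $H_+$-equivariant affine bundles.

It follows that $X^\circ$ is irreducible of codimension $\dim\fm$ and dominates $V'$. Its closure $X_0$ is a component of $X$. It is stable under the connected group $H^0$ and under $H_+$, and hence under $H$.

\emph{Step 2: passing from $G$ to $H$.} The subspace $Z$ meets the open subset $X^\circ$ of $X$, so $Z\subseteq X_0$. Choose $u_\pm\in V(\pm\rho)$ with $\omega(u_+,u_-)\ne0$. Since $2\rho$ is not a root, $\mu(u_++u_-)$ is a nonzero multiple of $\rho$. The determinants of the $n$ blocks of $\mu$ are therefore not all equal on $X_0$. Since $X_0$ is irreducible and $\mathfrak S_n$-stable, they are pairwise distinct at a general point of $X_0$.

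Let $\Omega\subseteq V$ be the open set where $\mu(v)^2$ has $n$ distinct eigenvalues. We have just seen that it meets $X_0$. For $v\in\Omega$, the generalized eigenspaces of $\mu(v)^2$ give the unique orthogonal decomposition of $\CC^{2n}$ into $\mu(v)$-stable symplectic planes. This defines an equivariant map $\Omega\to G/H$ with fiber $X\cap\Omega$. The group $H$ permutes the components of the fiber transitively, so the fiber equals $X_0\cap\Omega$. Hence $\CC(V)^G=\CC(X_0)^H$.

The stabilizer of a general point of $X_0$ lies in $H$ and fixes a general point of $V'$. This proves (1).

\emph{Step 3: passing from $H$ to $H_+$.} Choose a dense $H$-stable open set $U\subseteq V'$ on which the action is free and over which $U\times\CC^{2n}$ has a basis of equivariant sections. Choose $x\in X^\circ$ whose projection $x'$ lies in $U$. Some equivariant section takes at $x'$ a value whose $n$ components span the $B$-stable lines in the $E_i$. After shrinking $U$ around the orbit of $x'$, this section gives an equivariant morphism
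\[
\beta:U\to\prod\PP(E_i)=H/H_+
\]
which sends $x'$ to the base point.

Let $Y'$ be the fiber of $\beta$ over the base point, and let $Y$ be its preimage in $X_0$. Both are irreducible, by \S\ref{sec:fields} applied to the connected groups $B\subset H^0$. Moreover
\[
\CC(V')^H=\CC(Y')^{H_+},\qquad\CC(X_0)^H=\CC(Y)^{H_+}.
\]
The open set $Y\cap X^\circ$ contains $x$, so it is dense in $Y$. By \eqref{tower} it is a tower of equivariant affine bundles over an open subset of the vector bundle $Y'\times(V''/L_1)$. Since $H_+$ acts freely on $Y'$, three applications of Lemma \ref{noname} give (2).

\emph{Step 4: rationality.} The group $H$ acts generically freely on $M=\CC^{2n}\oplus\CC^{2n}$. The field $\CC(M)^H$ consists of the symmetric functions of $n$ determinants, so it is rational. By Lemma \ref{noname}, the field $\CC(V'\oplus M)^H$ is rational, and it is also purely transcendental of degree $4n$ over $\CC(V')^H$. Now (3) follows from (2).
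\end{proof}

\section{The representations of \texorpdfstring{$\Sp_4$}{Sp(4)}}

In this section $n=2$, and we prove Theorem \ref{main}(i).

\subsection{The representation of dimension 16}\label{sec:16}

Let $R=S_{2,1}\oplus S_{1,2}$ be the $H$-module induced from $S_{2,1}$.

\begin{lemma}\label{R}
The field $\CC(R)^H$ is rational.
\end{lemma}

\begin{proof}
Extend the action to $\widetilde H=\GL_2^2\rtimes\mathfrak S_2$ by twisting the two summands by $\det_1^{-1}$ and $\det_2^{-1}$ respectively. The center of $\GL_2^2$ then rescales the summands independently.

We claim that this action is generically free. A general $f\in S_{2,1}$ is equivalent to $x_1^2y_1+x_2^2y_2$. The stabilizer of this form in $\GL_2^2$ projects isomorphically onto the monomial matrices of the first factor. It acts on $\langle x_1y_1y_2,x_2y_1y_2\rangle$ by these matrices, with a sign on the antidiagonal ones. A general vector of this plane is therefore fixed by just one nontrivial element. That element is antidiagonal, and it acts nontrivially on the span of the other four monomials of $S_{1,2}$. So $\GL_2^2$ acts generically freely.

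Next regard $(f,g)\in R$ as the graphs of two quadratic maps $\phi,\psi$ in opposite directions between two projective lines. The critical points of $\phi$ and the critical values of $\psi$ have a cross-ratio, defined up to inversion. So do the critical points of $\psi$ and the critical values of $\phi$. An element outside $\GL_2^2$ fixing $(f,g)$ would force the two cross-ratios to agree. They differ in general, since the critical points and values of a quadratic map can be prescribed freely. This proves the claim.

Let $K=\CC(R)^{\widetilde H}$. The representation $\det_1\oplus\det_2$ has a dense orbit with stabilizer $H$. By Lemma \ref{noname}, $\CC(R)^H\cong K(s,t)$. That lemma also provides an equivariant rational map $R\dashrightarrow\PP^1\times\PP^1$. Removing the two rulings through its value turns $R\times\PP^1\times\PP^1$ into an affine bundle over an open subset of $R$. Therefore
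\[
\CC(R)^H\cong K(s,t)\cong\CC(R\times\PP^1\times\PP^1)^{\widetilde H}=\CC(R)^{\widetilde H_+},
\]
where $\widetilde H_+$ is the stabilizer of a point of $\PP^1\times\PP^1$.

In affine coordinates write $f=\sum f_{ij}x^iy^j$ and $g=\sum g_{ij}y^ix^j$, with $i\le2$ and $j\le1$. The identity component of $\widetilde H_+$ acts by affine substitutions in $x$ and in $y$, and by rescaling $f$ and $g$. A general orbit contains exactly one pair with
\[
f_{11}=g_{11}=0,\qquad f_{21}=f_{20}=g_{21}=g_{20}=1.
\]
The group $\mathfrak S_2$ acts linearly on the six remaining coefficients, and Lemma \ref{miyata} finishes the proof.
\end{proof}

\begin{theorem}\label{th:16}
The action of $G$ on $V=V_{(2,1)}$ is generically free, and $\CC(V)^G$ is rational.
\end{theorem}

\begin{proof}
View $V$ as a summand of $\operatorname{Hom}(\CC^5,\CC^4)$. Under $H^0$ we have $\CC^5=\CC z\oplus S_{1,1}$. The non-isotropic lines of $\CC^5$ form the orbit $G/H$ of $\CC z$. Evaluation at $z$ is a nonzero map $V\to\CC^4$, because the translates of $z$ span $\CC^5$. Its image is $H$-stable, so it is surjective. By \eqref{branch} its kernel is $R$.

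Up to nonzero constants, $(f,g)\in R$ acts on $S_{1,1}$ by pairing with $\partial_{x_1}f$, $\partial_{x_2}f$, $\partial_{y_1}g$ and $\partial_{y_2}g$. These forms are independent for $f=x_1^2y_1+x_2^2y_2$ and $g=x_2y_1^2+x_1y_2^2$. A general element of $V$ therefore has a non-isotropic line as its kernel. This gives an equivariant map $V\dashrightarrow G/H$ whose fiber is open in $R$. Apply Lemmas \ref{free} and \ref{R}.
\end{proof}

\subsection{The other irreducible representations}\label{sec:other}

\begin{theorem}\label{th:other}
Let $V=V_{(p,q)}$ with $p+q$ odd and $p\ge3$. Then $G$ acts generically freely on $V$, and $\CC(V)^G$ is rational.
\end{theorem}

\begin{proof}
Let $V''=S_{p,q}\oplus S_{q,p}$, and let $V'$ be the sum of the other terms of \eqref{branch}. Then $V'$ contains $S_{a-1,1}$ if $a=p-q\ge3$, and $S_{2,1}$ if $a=1$. So $H$ acts generically freely on $V'$. We take $\fm'=0$.

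Write the elements of $\fm\cong S_{1,1}$ as $\xi=\sum\xi_{ij}x_iy_j$. The root vector $e_{\e_1-\e_2}$ sends the highest vector of $S_{p-1,q+1}$ to that of $V$. By the Clebsch--Gordan rule, the component of $\xi f$ in $S_{p,q}$, for $f\in S_{p-1,q+1}$, is thus a fixed nonzero multiple of
\begin{equation}\label{CG}
(\xi_{11}x_1+\xi_{21}x_2)\,\partial_{y_2}f-(\xi_{12}x_1+\xi_{22}x_2)\,\partial_{y_1}f.
\end{equation}
The same holds with the roles of $x$ and $y$ exchanged.

\emph{The case $a\ge3$.} The types $(p\pm1,q\pm1)$ do not occur in $V''$, so $L_1=L_2=V''$ satisfies \eqref{isotropy}. For $f=x_1^{p-1}y_1^{q+1}+x_2^{p-1}y_2^{q+1}$, the four $\xi_{ij}$ multiply four different monomials in \eqref{CG}. Hence $f$ is good. Let $Z$ be the eigenspace of $(1,-1)\in H^0$ that contains $f$. This element acts as $-1$ on $\fm$, so $Z\subseteq X$. The weight $\rho=(p-1,q+1)$ is uneven, and $V(\pm\rho)\subseteq Z$.

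\emph{The case $a=1$.} Here $q\ge2$. Take $L_1=L_2=V''_{\ge3}$, which satisfies \eqref{isotropy} for reasons of degree. Let
\[
v=f+g,\qquad f=x_2^qy_2^p\in S_{q,p},\qquad g=x_1x_2^qy_2^q\in S_{p,q}.
\]
Suppose $\omega(\xi v,L_2)=0$. Then the components of $\xi v$ in $V''$ of degree at most $-3$ vanish. The component in $S_{p,q}$ is a nonzero multiple of $(\xi_{11}x_1+\xi_{21}x_2)x_2^qy_2^q$. Its terms have degree at most $1-2q\le-3$, so $\xi_{11}=\xi_{21}=0$. The component in $S_{q,p}$ is then a nonzero multiple of $(q\xi_{12}x_1-\xi_{22}x_2)x_2^{q-1}y_2^p$, and the same bound gives $\xi=0$. Thus $v$ is good.

Put $\rho=(p,-q)$. No sum of two of the weights $\pm\rho$, $-(q,p)$, $-(q-1,q)$ is a short root. We take for $Z$ the sum of these four weight spaces.

In both cases Theorem \ref{crit} applies with $d=2(p+1)(q+1)-4$. We have $d\ge8$ unless $(p,q)=(3,0)$. In that case $V'=R$, and we use Theorem \ref{crit}(2) together with Lemma \ref{R}.
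\end{proof}

\subsection{The reducible representations}\label{sec:red}

\begin{proof}[Proof of Theorem \ref{main}(i)]
A faithful representation $V$ has an irreducible summand of odd degree. If some such summand differs from $\CC^4$, the claim follows from Theorems \ref{th:16} and \ref{th:other} and Lemma \ref{noname}.

So let $V=\CC^4\oplus W$. Then $\CC(V)^G=\CC(W)^J$, where $J$ is the stabilizer of a nonzero vector $e\in\CC^4$. The group $J$ is connected and has no nontrivial characters. Hence its rational invariants and covariants on $W$ have invariant denominators. It acts through $\SL_2$ on the plane $E=e^\perp/\CC e$.

If $W$ is a sum of trivial modules and at most one copy of $\CC^4$, then $\CC(W)^J$ is generated by linear forms and we are done. In all other cases there is a nonzero homogeneous $J$-covariant $W\to E$. It suffices to give one on a summand of $W$.
\begin{itemize}
\item On $\CC^4\oplus\CC^4$ take $(y,y')\mapsto\omega(e,y)y'-\omega(e,y')y$.
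\item On $\CC^5\subset\Lambda^2\CC^4$ take contraction with $e$.
\item On $\fg$ take $\xi\mapsto\xi^2e$.
\item Any other nontrivial irreducible module $W_0\neq\CC^4$ has dimension greater than $\dim G$. Its general stabilizer is therefore finite \cite{AVE}. Hence $G$ acts generically freely on $\CC^4\oplus W_0$, and $J$ does so on $W_0$. Lemma \ref{noname} gives a nonzero rational covariant. Clear its denominator and take a nonzero homogeneous component.
\end{itemize}

Let $K=\CC(\PP(W))^J$. The stabilizer in $J$ of a point of $\PP(E)$ is connected and solvable, so $\CC(\PP(W)\times\PP(E))^J$ is rational by Lemma \ref{miyata}. The complement of the graph of the covariant is generically an affine line bundle over $\PP(W)$. By the same lemma, this rational field is $K$ or $K(t)$. In either case $K(t)$ is rational.

Finally $W$ is birationally a line bundle over $\PP(W)$, so $\CC(W)^J$ is $K(t)$ or $K$. If it is $K$, every polynomial invariant has degree zero, and then $\CC(W)^J=\CC$.
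\end{proof}

\section{The representations of \texorpdfstring{$\Sp_{2n}$}{Sp(2n)} for \texorpdfstring{$n\ge3$}{n at least 3}}

Let $n\ge3$, and let $V=V_\lambda$ be as in Lemma \ref{summand}. We first reduce Theorem \ref{crit} to a statement about weights.

\begin{lemma}\label{weights}
Let $\nu_1,\dots,\nu_r$ be weights of $V$. Assign to each short root $\alpha$ an index $k(\alpha)$, and put $\tau_\alpha=\nu_{k(\alpha)}+\alpha$. Suppose that:
\begin{itemize}
\item[(a)] each $\tau_\alpha$ is a weight of $V$, and it has at least three nonzero coordinates or has no coordinate equal to $\pm1$;
\item[(b)] $|\tau_\alpha|\ge3$, except that $|\tau_\alpha|=1$ is allowed when $|\lambda|=3$ and $|\alpha|=-2$;
\item[(c)] $\tau_\alpha-\nu_l$ is not a short root for $l<k(\alpha)$;
\item[(d)] for some uneven weight $\rho$ of $V$, no sum of two of $\pm\rho,-\nu_1,\dots,-\nu_r$ is a short root.
\end{itemize}
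Then $G$ acts generically freely on $V$, and $\CC(V)^G$ is rational.
\end{lemma}

\begin{proof}
Let $V'$ be the sum of the isotypic components of the type given by Lemma \ref{summand} and of its permutations. Let $V''$ be the sum of the others. Then $H$ acts generically freely on $V'$. A weight of $V'$ has at most two nonzero coordinates, one of which is $\pm1$. So (a) implies $V(\tau_\alpha)\subseteq V''$.

If $|\lambda|\ge5$, take $\fm'=0$ and $L_1=L_2=V''_{\ge3}$. If $|\lambda|=3$, let $\fm'$ be spanned by the $e_{\e_i+\e_j}$ with $i\neq j$, and take $L_1=V''_{\ge1}$ and $L_2=V''_{\ge3}$. In both cases \eqref{isotropy} holds for reasons of degree. By (b), $V(\tau_\alpha)$ lies in $L_1$, and it lies in $L_2$ when $e_{-\alpha}\notin\fm'$.

A root vector defines a nonzero map between any two weight spaces of $V$ that differ by its root. So for general $v_k\in V(-\nu_k)$ we can choose $u_\alpha\in V(\tau_\alpha)$ with $\omega(e_{-\alpha}v_{k(\alpha)},u_\alpha)=1$. Put $v=\sum t^kv_k$, and consider the matrix
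\[
A_{\gamma\alpha}=t^{-k(\alpha)}\,\omega(e_{-\gamma}v,u_\alpha)
\]
indexed by pairs of short roots. The vector $v_l$ contributes to $A_{\gamma\alpha}$ only if $\tau_\alpha-\nu_l=\gamma$. By (c), $A$ tends to the identity as $t\to0$. For small $t\neq 0$ all its principal minors are therefore nonzero. The minor on the roots with $e_{-\alpha}\in\fm'$ and the complementary minor show that $v$ is good.

By (d) we may take $Z=V(\rho)+V(-\rho)+\sum V(-\nu_k)$. The $u_\alpha$ are independent and have positive degree, so $\dim V''\ge4n(n-1)$. Hence $d\ge2n(n-1)\ge4n$, and Theorem \ref{crit} applies.
\end{proof}

\begin{remark}\label{six}
Short roots have norm $2$. Condition (c) is therefore automatic for every pair of weights with $\|\nu_k-\nu_l\|\ge6$.
\end{remark}

By Lemma \ref{noname}, Theorem \ref{main}(ii) follows from the three theorems below.

\subsection{Degree at least seven}\label{sec:7}

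\begin{theorem}
If $n\ge3$ and $|\lambda|\ge7$ is odd, then $G$ acts generically freely on $V_\lambda$, and $\CC(V_\lambda)^G$ is rational.
\end{theorem}

\begin{table}[htbp]
\caption{Weights for $|\lambda|\ge7$. For $n>7$ the vectors are extended by zeros.}\label{tab:weights}
\small
\renewcommand\arraystretch{1.15}
\[
\begin{array}{cccll}
n & \lambda^0 & k & \nu_k & \text{Short roots with } k(\alpha)=k\\ \hline
3 & (3,2,2) & 1 & (2,2,1) & \text{all not listed below}\\
 & & 2 & (0,0,3) & \e_1+\e_2\\
 & & 3 & (0,2,3) & -\e_1-\e_3\\
 & & 4 & (2,0,3) & -\e_2-\e_3\\ \hline
4 & (2,2,2,1) & 1 & (2,1,1,1) & \text{all not listed below}\\
 & & 2 & (-1,2,2,2) & \e_1-\e_j;\ \ -\e_i-\e_j\ (i,j\ge2)\\
 & & 3 & (1,-1,-1,2) & \e_1+\e_2;\ \ \e_1+\e_3\\
 & & 4 & (1,2,-1,-1) & \e_1+\e_4\\ \hline
5 & (2,2,1,1,1) & 1 & (1,1,1,1,1) & \text{all}\\ \hline
6 & (2,1^5) & 1 & (1,1,1,1,1,0) & \text{all not listed below}\\
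 & & 2 & (0,0,0,0,0,1) & \e_i+\e_j\ (i,j\le5)\\ \hline
\ge7 & (1^7) & 1 & (1,1,1,1,1,0,0) & \text{all without a term } +\e_i,\ i\le5\\
 & & 2 & (0,0,0,0,1,1,1) & \e_i-\e_j\ (i\le4);\ \ \e_i+\e_j\ (i\le4,\ j\ne5,6,7)\\
 & & 3 & (1,1,-1,1,-1,1,1) & \e_5-\e_j\ (j\ne3);\ \ \e_5+\e_j\ (j=3\text{ or }j\ge8)\\
 & & 4 & (1,1,0,-1,0,0,0) & \e_i+\e_j\ (i=3,4,5;\ j=6,7)\\
 & & 5 & (0,0,1,1,-1,0,0) & \e_i+\e_j\ (i=1,2;\ j=6,7)\\
 & & 6 & (0,0,1,0,0,1,-1) & \e_i+\e_5\ (i=1,2,4)\\
 & & 7 & (1,1,0,-1,0,1,1) & \e_5-\e_3\\ \hline
\end{array}
\]
\end{table}

\begin{proof}
Use the data in Table \ref{tab:weights}. The partition $\lambda^0$ is the smallest partition of $7$ with at most $n$ parts in the dominance order. By \eqref{dominance}, every weight of $V_{\lambda^0}$ is a weight of $V_\lambda$.

Each $\nu_k$ and each $\tau_\alpha$ is a weight of $V_{\lambda^0}$, and $|\tau_\alpha|\ge3$. The only $\tau_\alpha$ with fewer than three nonzero coordinates are $(3,2,0)$ and $(2,3,0)$. This gives (a) and (b).

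By Remark \ref{six}, condition (c) needs checking only in the following cases. For $n=3$, the weights $\tau_\alpha=(-1,2,2)$ and $(2,-1,2)$ have distance at least $4$ from the earlier $\nu_l$. For $n\ge7$, the same holds for $\tau_\alpha=(1,1,-1,-1,1,1,1)$, which belongs to $k=7$. Among $\nu_1,\dots,\nu_6$, the differences of norm less than $6$ are
\begin{align*}
\nu_4-\nu_1&=(0,0,-1,-2,-1,0,0),&\nu_5-\nu_1&=(-1,-1,0,0,-2,0,0),\\
\nu_6-\nu_2&=(0,0,1,0,-1,0,-2),&\nu_6-\nu_5&=(0,0,0,-1,1,1,-1).
\end{align*}
In each case, adding a root assigned to the later weight leaves the norm at least $4$.

For (d), take $\rho=(2,-1,0,0,0)$ if $n=5$ and $\rho=\nu_1$ otherwise. Each $\rho\pm\nu_k$ is zero or has norm at least $4$. A sum $\nu_k+\nu_l$ can be a short root only if $k\neq l$ and both terms have degree $1$. This leaves $\nu_3,\nu_4$ for $n=4$ and $\nu_4,\nu_5,\nu_6$ for $n\ge7$. The sums of two of these have norm at least $4$.
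\end{proof}

\subsection{Degree five}\label{sec:5}

\begin{theorem}
If $n\ge15$ and $|\lambda|=5$, then $G$ acts generically freely on $V_\lambda$, and $\CC(V_\lambda)^G$ is rational.
\end{theorem}

\begin{proof}
Write $n=5s+r$ with $0\le r<5$. Consider the five-element sets $\{5i-4,\dots,5i\}$ for $1\le i\le s$. If $r>0$, add one more, made of the last $r$ indices and $5-r$ of the indices $4,5,9,10$. Consider also the three disjoint triples $\{i,i+5,i+10\}$, $i=1,2,3$. Let the $\nu_k$ be the indicator vectors of all these sets. They have mutual distance at least $6$ and degree at least $3$. So (c) holds, and (d) holds with $\rho=\nu_1$.

Assign $-\e_i-\e_j$ to a five-element set containing $i$. Assign $\e_i\pm\e_j$ to a triple containing neither $i$ nor $j$. Then each $\tau_\alpha$ has degree at least $3$, and it has three or five nonzero coordinates, all equal to $\pm1$. This gives (a) and (b).
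\end{proof}

\subsection{Degree three}\label{sec:3}

Here we use the standard greedy construction of a hypergraph without short cycles.

\begin{lemma}\label{triples}
For $n\ge10^6$ there are $4n$ triples in $\{1,\dots,n\}$, each with one marked point, such that every index is the marked point of four triples and the incidence graph of points and triples has no cycle of length at most $8$.
\end{lemma}

\begin{proof}
Choose the triples one at a time. Use as unmarked points only indices which so far lie in at most $24$ triples. There are at most $12n$ incidences, so at least $n/2$ indices are always available. No index ever lies in more than $29$ triples.

Call two indices adjacent if they lie in a common triple. At most $59^3$ indices are within three steps of a given one, and $2\cdot59^3<n/2$. Any prescribed marked point can therefore be completed to a triple whose points are pairwise more than three steps apart. Adding this triple creates no cycle through fewer than five triples.
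\end{proof}

\begin{theorem}
If $n\ge10^6$ and $|\lambda|=3$, then $G$ acts generically freely on $V_\lambda$, and $\CC(V_\lambda)^G$ is rational.
\end{theorem}

\begin{proof}
Among the four triples $\{a,b,j\}$ marked at $j$, give two the weight $\e_a+\e_b+\e_j$ and two the weight $\e_a+\e_b-\e_j$. Let the $\nu_k$ be these $4n$ weights. Their supports meet pairwise in at most one point, so (d) holds with $\rho=\nu_1$.

Let $i\ne j$. Call a triple $\{a,b,j\}$ marked at $j$ \emph{bad} for $i$ if it contains $i$, or if some other triple contains $i$ together with $a$ or $b$. Two bad triples would give two different paths of length at most $4$ from $j$ to $i$ in the incidence graph. By Lemma \ref{triples}, at most one triple marked at $j$ is bad for $i$.

Assign $\pm\e_i-\e_j$ to a weight $\e_a+\e_b+\e_j$, and $\e_i+\e_j$ to a weight $\e_a+\e_b-\e_j$. In each case use a triple marked at $j$ that is not bad for $i$. Then $\tau_\alpha=\e_a+\e_b\pm\e_i$, with the minus sign exactly when $|\alpha|=-2$. This gives (a) and (b). The support of $\tau_\alpha$ meets every other triple in at most one point, which gives (c).
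\end{proof}

\end{document}
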